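\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fL}{\mathfrak L}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Bessel Functions and Kloosterman Integrals for Nilpotent Orbits}
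\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miao proved that the Bessel functions of generic representations of
$\GL_n(\mathbb Q_p)$ are locally integrable. We prove local integrability for
the Bessel distributions attached to an arbitrary nilpotent orbit and a tempered
representation of an arbitrary reductive $p$-adic group. For non-degenerate
characters of a maximal unipotent subgroup, temperedness is not needed. For
general orbits it cannot be weakened to unitarity, as an example on $\SO(7)$
shows. As an application, every irreducible smooth representation has a non-zero
locally integrable Bessel function for a suitable degenerate Whittaker model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, Background and Earlier Work}

Classical Bessel functions enter the theory of automorphic forms as the kernels
in the formulas of Voronoi, Petersson and Kuznetsov. In terms of representations,
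such a kernel is the matrix coefficient of two Whittaker functionals. This
description makes sense over a $p$-adic field, but it only defines a
distribution. One wants to know that the distribution is a locally integrable
function, as Harish-Chandra proved for characters \cite{HC70,HC99}.

Baruch settled this question for $\GL(2)$ and $\GL(3)$ \cite{Ba97,Ba04}. Miao
\cite{Mi22} settled it for $\GL_n(\mathbb Q_p)$, by combining the germs of
Jacquet and Ye \cite{JY96} with Stevens' method \cite{St87} for Kloosterman sums;
other bounds for these sums are in \cite{BM24,Li24}. Following
\cite{CCL26,CLYY26}, Cai, Chai, Liu and Yang \cite{CCLY26} recently treated all
split $p$-adic groups (see also the earlier preprint \cite{Ch16}).

These results concern generic representations and regular nilpotent orbits.
However, every nilpotent orbit gives a unipotent group $U$ with a character
$\psi$, and by M\oe glin and Waldspurger \cite{MW87} the resulting models are the
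natural substitute for the Whittaker model of a non-generic representation. The
corresponding Bessel distribution of $\pi$ is the Fourier coefficient
\[
 J_\pi(g)=\int_U\Theta_\pi(gu)\,\psi^{-1}(u)\,du
\]
of its character. For the zero orbit this is the character itself, and for a
regular orbit it is the usual Bessel distribution.

Our main result (Theorem \ref{main}) is that $J_\pi$ is a locally integrable
function for every connected reductive $p$-adic group, every nilpotent orbit and
every tempered $\pi$. The same holds for the coefficients of individual
functionals given by stable integrals. These functions are locally $L^{1+\epsilon}$
and have tempered growth on average. When $U$ is a maximal unipotent subgroup, we
obtain local integrability for all $\pi$, without assuming that the group is
quasi-split. This contains the local integrability theorems of \cite{Mi22} and
\cite{CCLY26}. One might expect it for all orbits and all $\pi$, or at least all
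unitary $\pi$. We show that this is false (Theorem \ref{counter}).

The proof uses no germ expansion. We dominate characters and matrix coefficients
by one explicit weight, and show that under this weight the argument of $\psi$
cannot concentrate. Plancherel's formula then gives a power saving in $L^1$.

The paper is arranged as follows. Section 2 defines the distributions and states
the results. Section 3 reduces the main theorem to a single estimate, Theorem
\ref{key}. Section 4 studies the weight on a double coset, and Section 5 proves
the estimate. The main theorem is proved in Section 6. Section 7 gives
applications, including a Bessel function for every irreducible smooth
representation. The Appendix contains the counterexample.

Several tools are borrowed. The compact groups of Section 2 are those of Rodier
\cite{Ro75} and \cite{MW87}, and the stable pairing extends that of Lapid and Mao
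\cite{LM15}. The torus action of Section 4 is Stevens'. Lemma \ref{oneside} is a
relative of the convergence results in \cite[\S6.3]{SV17} and \cite{CCLY26}.
Harish-Chandra's theorem on characters is used, and is not reproved.

\section{Bessel Distributions for Nilpotent Orbits}

Let $F$ be a finite extension of $\mathbb Q_p$, with integers $\fo$, uniformizer
$\varpi$ and residue cardinality $q$. Let $\psi_F$ be an additive character of
conductor $\fo$. Let $G$ be the group of $F$-points of a connected reductive
group, and fix a non-degenerate invariant symmetric form $\langle\,,\rangle$ on
its Lie algebra $\fg$. Let $A$ be a maximal split torus, $M$ its centralizer,
$P=MN$ a minimal parabolic subgroup, $\bar P=M\bar N$ its opposite, and $S$ the
set of simple roots. Put $\delta(m)=|\det\Ad(m)|_{\fn}|$. Let $K$ be a special
maximal compact subgroup in good position, and let $w\in K$ represent the longest
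Weyl element $w_0$.

We give $\fg$ the maximum norm in a basis of $A$-weight vectors. A faithful
representation gives a submultiplicative, bi-$K$-invariant norm
$\|g\|=\|g^{-1}\|\ge1$. Put $G_T=\{g:\|g\|\le T\}$. Let $\Xi$ be
Harish-Chandra's function and $\Xi_d(g)=\Xi(g)(1+\log\|g\|)^d$. The matrix
coefficients of a tempered representation are $\ll\Xi_d$ for some $d$ \cite{Wa03}.

Fix a nilpotent orbit in $\fg$. It contains the element $f$ of an
$\mathfrak{sl}_2$-triple $(e,h,f)$ in which $h$ comes from a dominant cocharacter
of $A$, also written $h$. Let $\fg=\bigoplus\fg_i$ be the grading by $h$, and put
\[
 L=Z_G(h),\qquad U=\exp\fg_{\ge2},\qquad \psi(\exp X)=\psi_F(\langle f,X\rangle).
\]
The group $U\subseteq N$ is normal in $P$. The character $\psi$ factors through
the homomorphism $\pr:U\to\fg_2$ given by the degree two part of the logarithm.
Recall that $\alpha(h)\in\{0,1,2\}$ for $\alpha\in S$, and that $-w_0h=h$. Put
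$S_2=\{\alpha\in S:\alpha(h)=2\}$. Then $U=N$ exactly when $S_2=S$. By the graded
Jacobson--Morozov theorem, every non-degenerate character of $N$ arises this way.

Let $\beta(X,Y)=\langle f,[X,Y]\rangle$. Fix lattices $\Lambda_i\subset\fg_i$ for
$i\le0$. For $i\ge2$ put
$\Lambda_i=\{X\in\fg_i:\beta(X,\Lambda_{2-i})\subseteq\fo\}$, which is a lattice
because $\operatorname{ad}f$ is injective on $\fg_i$. Let $\Lambda_1\subset\fg_1$
be any lattice with $\beta(\Lambda_1,\Lambda_1)\subseteq2\fo$. With
$\Lambda=\bigoplus\Lambda_i$ and $a_n=h(\varpi^{-n})$, define for large $n$ the
compact groups
\[
 K_n=a_n\exp(\varpi^n\Lambda)a_n^{-1},\quad
 U_n=\exp\bigoplus_{i\ge2}\varpi^{n(1-i)}\Lambda_i,\quad
 C_n=\exp\bigoplus_{i\le0}\varpi^{n(1-i)}\Lambda_i .
\]
Then $K_n=U_n\exp(\Lambda_1)C_n$. The $U_n$ increase to $U$, the $C_n$ decrease
to $1$, and neither depends on $\Lambda_1$. Writing $X_+$ and $X_-$ for the parts
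of $X$ in $\fg_{\ge2}$ and $\fg_{\le0}$, put
\[
 \chi_n(a_n\exp(X)a_n^{-1})
 =\psi_F\bigl(\varpi^{-2n}(\langle f,X\rangle-\tfrac12\beta(X_+,X_-))\bigr).
\]
By the Campbell--Hausdorff formula, for large $n$ the coboundary of $\chi_n$ is
$\psi_F(\varpi^{-2n}(\frac12\beta(X_1,Y_1)-\beta(Y_+,X_-)))=1$. So $\chi_n$ is a
character of $K_n$. It equals $\psi$ on $U_n$ and is trivial on $\exp\Lambda_1$
and on $C_n$.

Let $\pi$ be admissible, with contragredient $\tilde\pi$ and twisted Jacquet
module $\pi_{U,\psi}$. Let $e_n$ be the projector onto the
$(U_n,\psi)$-eigenvectors of $\pi$, and $\tilde e_n$ the projector for
$(\tilde\pi,\psi^{-1})$. If $v$ is fixed by $\exp\Lambda_1$ and $C_n$, the
factorization of $K_n$ shows that $e_nv$ is a $(K_n,\chi_n)$-eigenvector. This
applies to any given $v$ once $\Lambda_1$ is small and $n$ is large.

\begin{prop}\label{pairing}
For $v\in\pi$ and $\tilde v\in\tilde\pi$, the integral
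$\int_{U_n}\langle\pi(u)v,\tilde v\rangle\psi^{-1}(u)\,du$ is independent of $n$
for large $n$. Its value $(v,\tilde v)_\psi$ defines a non-degenerate pairing
between $\pi_{U,\psi}$ and $\tilde\pi_{U,\psi^{-1}}$.
\end{prop}

\begin{proof}
Let $n$ be large in terms of $\Lambda$, and let $v,\tilde v$ be fixed by
$\exp\Lambda_1$ and $C_n$. The integral over $U_{n+1}\setminus U_n$ is unchanged
if we replace them by $e_nv,\tilde e_n\tilde v$. An element of this set is
$u=a_n\exp(X)a_n^{-1}$ with $X\in\fg_{\ge2}$, $|X|\ll q^{-n}$ and
$X\notin\varpi^n\Lambda$. Choose $Y\in\varpi^n\Lambda\cap\fg_{\le0}$ with
$\psi_F(\varpi^{-2n}\beta(X,Y))\ne1$, and put $k=a_n\exp(Y)a_n^{-1}$. Since
$\Ad(\exp X)Y=Y+[X,Y]+O(q^{-3n})$, we have $uku^{-1}\in K_n$ and
$\chi_n(uku^{-1})\ne1=\chi_n(k)$. Hence
$\langle\pi(u)e_nv,\tilde e_n\tilde v\rangle=0$. The same holds for all larger
$n$, so the integral stabilizes at $\vol(U_n)\langle e_nv,\tilde v\rangle$.

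The pairing clearly factors through the twisted Jacquet modules. If $v$ has
non-zero image in $\pi_{U,\psi}$, then $e_nv\ne0$, so $e_nv$ pairs non-trivially
with some $(K_n,\chi_n^{-1})$-eigenvector $\tilde v$. By the formula just proved,
$(v,\tilde v)_\psi\ne0$. The other variable is treated in the same way.
\end{proof}

We say that the functionals $(\cdot,\tilde v)_\psi$ and $(v,\cdot)_\psi$ are of
\emph{integral type}. If $\pi_{U,\psi}$ is finite-dimensional, all
$\psi$-equivariant functionals on $\pi$, and all $\psi^{-1}$-equivariant ones on
$\tilde\pi$, are of this type.

\begin{defn}
For $\eta\in C_c^\infty(G)$ write
$\pi(\eta)=\sum_i\langle\cdot,\tilde v_i\rangle v_i$. For
$\lambda\in\Hom_U(\pi,\psi)$ and $\tilde\lambda\in\Hom_U(\tilde\pi,\psi^{-1})$,
the Bessel distributions are
\[
 J_\pi(\eta)=\sum_i(v_i,\tilde v_i)_\psi,\qquad
 B_{\lambda,\tilde\lambda}(\eta)=\lambda(\pi(\eta)\tilde\lambda)
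 =\sum_i\lambda(v_i)\tilde\lambda(\tilde v_i).
\]
\end{defn}

For irreducible $\pi$, Proposition \ref{pairing} shows that $J_\pi\ne0$ if and
only if $\pi_{U,\psi}\ne0$. If this space is finite-dimensional, $J_\pi$ is a
finite sum of distributions $B_{\lambda,\tilde\lambda}$. The definitions give the
following limits of distributions:
\begin{align}
 J_\pi&=\lim_n\int_{U_n}\Theta_\pi(gu)\psi^{-1}(u)\,du,\label{limJ}\\
 B_{\lambda,(v,\cdot)_\psi}&=\lim_n\int_{U_n}\lambda(\pi(gu)v)\psi^{-1}(u)\,du,
 \label{limW}\\
 B_{(\cdot,\tilde v)_\psi,(v,\cdot)_\psi}&=\lim_n\int_{U_n\times U_n}
 \langle\pi(u_1gu_2)v,\tilde v\rangle\psi^{-1}(u_1u_2)\,du_1du_2.\label{limB}
\end{align}

\begin{thm}\label{main}
There is $\epsilon_G>0$ such that the following holds for every nilpotent orbit
and every irreducible smooth representation $\pi$ of $G$.
\begin{enumerate}
\item If $\pi$ is tempered, then $J_\pi$, and every $B_{\lambda,\tilde\lambda}$
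with $\lambda,\tilde\lambda$ of integral type, is given by a function
$j\in L^{1+\epsilon_G}_{\loc}(G)$. The limits \eqref{limJ} and \eqref{limB} hold
in this space and almost everywhere. Moreover,
\begin{equation}\label{global}
 \int_{G_T}|j(g)|\,\Xi(g)\,dg\ll_\epsilon T^\epsilon\qquad(T\ge2,\ \epsilon>0).
\end{equation}
\item If $U=N$, then $J_\pi$ and all $B_{\lambda,\tilde\lambda}$ are given by
functions in $L^{1+\epsilon_G}_{\loc}(G)$, whether or not $\pi$ is tempered.
\end{enumerate}
\end{thm}

\begin{thm}\label{counter}
Let $d\ge5$ be odd and let $G$ be the split group $\SO(d+2)$. There are a
nilpotent orbit of Jordan type $(3,1^{d-1})$ and an irreducible unitary $\pi$
with $\dim\pi_{U,\psi}=1$, such that $J_\pi$ is not a locally integrable
function. For $d\ge7$ it is not even a measure.
\end{thm}

\begin{rmk}
We do not determine the best value of $\epsilon_G$.
\end{rmk}

\section{Reduction of the Proof}

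The letters $c,C,C'$ denote positive constants which depend only on $G$ and the
data fixed above, and which may change from line to line. Constants implied by
$\ll$ may also depend on the representation or function under discussion.

\subsection{Reduction Step 1: The function $\Delta$}
Let $\Delta(g)^2$ be the absolute value of the determinant of
$\Ad(g):\fn\to\fg/\bar\fp\cong\fn$. Then
\[
 \Delta(\bar nm\,g\,m'n)=\delta(mm')^{1/2}\Delta(g)
 \qquad(\bar n\in\bar N,\ m,m'\in M,\ n\in N),
\]
and $\Delta(g)\ne0$ exactly on $\bar NMN$. The components of $g=\bar nmn$ are
regular functions on this open set, so
\begin{equation}\label{coord}
 \|\bar n\|,\ \|m\|,\ \|n\|\ll\|g\|^{C}\Delta(g)^{-C'}.
\end{equation}
Extend the characters $|\alpha|$ from $A$ to $M$, and let $M^+$ be defined by
$|\alpha(m)|\ge1$ for all $\alpha\in S$. By \cite[I.1, II.1]{Wa03}, $G=KM^+K$,
and for $m\in M^+$
\begin{equation}\label{Xi}
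 \vol(KmK)\asymp\delta(m),\qquad
 1\ll\delta(m)^{1/2}\,\Xi(m)\ll(1+\log\|m\|)^C.
\end{equation}

\begin{lem}\label{Delta}
We have $\Xi(g)\Delta(g)\ll(1+\log\|g\|)^C$. For $0<s<1$,
\[
 \int_{K\times K}\Delta(k_1gk_2)^{-s}dk_1dk_2\ll_s\Xi(g)^s,
 \qquad\text{and hence}\qquad \int_{G_T}\Delta(g)^{-s}dg\ll_sT^C .
\]
\end{lem}

\begin{proof}
For $m\in M^+$ the norm of $m$ on $\bigwedge^{\dim N}\fg$ is $\ll\delta(m)$. With
\eqref{Xi} this gives the first claim. Write $g\in\bar Nm(g)k(g)$ for the Iwasawa
decomposition. For $n\in N$ we have $\Delta(k(n))=\delta(m(n))^{-1/2}$. So
$\int_K\Delta^{-s}$ is a multiple of $\int_N\delta(m(n))^{-1+s/2}dn$, a standard
intertwining integral, which converges for $s<1$ \cite[IV.2]{Wa03}. Now
integrate first in $k_2$, and apply H\"older's inequality and
$\Xi(g)=\int_K\delta(m(kg))^{-1/2}dk$.
\end{proof}

For $\GL(n)$, this local integrability of $\Delta^{-s}$ is derived in \cite{Mi22}
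from the work of D\c abrowski and Reeder.

\subsection{Reduction Step 2: A weight, and Kloosterman integrals}
We use parameters $T\ge2$ and $R\ge1$, and put $H=TR$. Fix a constant $B\ge1$.
We write $X\la Y$ if $X\ll_{\epsilon,B}H^\epsilon Y$ for every $\epsilon>0$.
Define $\omega(y)=\Delta(yw)^{-1}$ if
\begin{equation}\label{good}
 \|y\|\le H^B\quad\text{and}\quad
 \Delta(y),\ \Delta(wy),\ \Delta(yw),\ \Delta(wyw)\ge H^{-B},
\end{equation}
and $\omega(y)=0$ otherwise. This function is bi-invariant under $M\cap K$.

\begin{defn}
Consider a family of pairs $(\Phi,R)$, where $\Phi$ is a measurable function on
$G\times U$. We call it \emph{dominated} if there are $B$ and an open subgroup
$L_0\subseteq L\cap K$ such that $\Phi(zgz^{-1},zuz^{-1})=\Phi(g,u)$ for
$z\in L_0$, and such that, uniformly in the pair and in $T$, for $g\in G_T$
\begin{equation}\label{dom}
 |\Phi(g,u)|\la\int_N\omega(n^{-1}gun)\,\one_{\max(\|n\|,\|un\|)\ge R}\,dn+E(g,u),
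\end{equation}
where $E\ge0$ and $\int_{G_T\times U}E\ll H^{-1}$.
\end{defn}

The following estimate is proved in Section 5.

\begin{thm}\label{key}
There is $\theta>0$, depending only on $G$, such that in any dominated family the
function $I_\Phi(g)=\int_U\Phi(g,u)\psi^{-1}(u)\,du$ satisfies
\[
 \int_{G_T}|I_\Phi|\,\Xi\la1,\qquad\int_{G_T}|I_\Phi|\la T^CR^{-\theta}.
\]
\end{thm}

\begin{lem}\label{criterion}
Fix $b\ge1$ and $d$. Suppose that on $G_T\times U$ the function $\Phi$ is
supported in $\|u\|\le H^b$, and that
\[
 |\Phi(g,u)|\ll\iint_{\|n\|,\|m\|\le H^b}\Xi_d(m^{-1}n^{-1}gunm)\,
 \one_{\max(\|n\|,\|un\|)\ge R}\;\delta(m)^{-1}dn\,dm,
\]
where $n\in N$ and $m\in M$. Then \eqref{dom} holds if $B$ is large in terms of
$b$ and $d$.
\end{lem}

\begin{proof}
Put $y=n^{-1}gun$. Since $\Delta(m^{-1}ymw)=\delta(m)^{-1}\Delta(yw)$, Lemma
\ref{Delta} gives $\delta(m)^{-1}\Xi_d(m^{-1}ym)\la\omega(y)$ whenever
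\eqref{good} holds. The range of $m$ has volume $\la1$. For fixed $n,u$, Lemma
\ref{Delta} with $s=1/2$ shows that the $g\in G_T$ for which \eqref{good} fails
have volume $\ll H^{Cb-B/2}$. The integrand and the volumes of the other ranges
are bounded by powers of $H$ independent of $B$. So this part can be taken as $E$.
\end{proof}

Choose $n_0$ large and $c$ small, and put $R_n=q^{cn}$. Then
$R_n^2\le\|u\|\le R_n^{C}$ for $u\in U_{n+1}\setminus U_n$ and $n\ge n_0$. We take
$L_0$ small enough to preserve the lattices $\Lambda_i$, $i\geq 2$, so that it
normalizes every $U_n$.

\begin{prop}\label{domK}
Let $\varphi$ be a function on $G$, bi-invariant under an open subgroup
containing $L_0$, with $|\varphi|\ll\Xi_d$. For an open set
$\mathcal E\subseteq U\times U$ stable under conjugation by $L_0$, put
\[
 \Phi(g,u)=\int_U\varphi(v^{-1}guv)\one_{\mathcal E}(v^{-1},uv)\,dv,
 \quad\text{so that}\quad
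 I_\Phi(g)=\int_{\mathcal E}\varphi(u_1gu_2)\psi^{-1}(u_1u_2)\,du_1du_2 .
\]
The pairs with $\mathcal E\subseteq U_{n+1}^2\setminus U_n^2$ and $R=R_n$,
together with $\mathcal E=U_{n_0}^2$ and $R=1$, form a dominated family.
\end{prop}

\begin{proof}
Bound $\varphi$ by $\Xi_d$, and enlarge $\mathcal E$ to the set
$R\le\max_i\|u_i\|\le H^b$, for a suitable $b$. The new integrand is unchanged
when $v$ is replaced by $vk$ with $k\in K$. So the integral is a constant
multiple of the part of the integral in Lemma \ref{criterion} where
$n\in U(N\cap K)$ and $m\in M\cap K$.
\end{proof}

\subsection{Reduction Step 3: Tempered characters}
Let $(\pi,V)$ be irreducible and tempered, and let $D$ be the Weyl discriminant.
There is $s_0>1/2$, depending only on $G$, such that
\begin{equation}\label{HC}
 |\Theta_\pi(y)|\ll|D(y)|^{-1/2}(1+\log\|y\|)^d,\qquad
 \int_{G_T}|D(y)|^{-s_0}dy\ll T^C .
\end{equation}
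The first bound, for some $d$, is the weak inequality for tempered characters
\cite{HC99,Cl91}. Local integrability of $|D|^{-s_0}$ is proved in \cite{HC70}.
To get polynomial growth, resolve the boundary and the divisor of $D$ in a
compactification of $G$. The measure $|D|^{-s_0}\|y\|^{-C}dy$ is then locally
bounded by a monomial one. Its exponents along divisors lying over $G$ exceed
$-1$ by local integrability, and the others exceed $-1$ when $C$ is large.

For regular semisimple $y$ put $\|y\|_{\reg}=\|y\|\max(1,|D(y)|^{-1})$.

\begin{lem}\label{majorant}
For some $d$,
$\displaystyle|\Theta_\pi(y)|\ll\int_{\|x\|\ll\|y\|_{\reg}^C}\Xi_d(x^{-1}yx)\,dx$.
\end{lem}

\begin{proof}
Let $x_0$ be the vertex of the reduced building fixed by $K$, let $\mathfrak k$
be its Moy--Prasad lattice, and put $K(n)=\exp(\varpi^n\mathfrak k)$. For large
$n$ this is a normal subgroup of $K$ with Iwahori factorizations. Fix such an
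$n_1$ with $V_1=V^{K(n_1)}\ne0$. The spaces $\pi(km)V_1$, for $k\in K$ and
$m\in M^+$, span $V$. By \cite{HC80}, the operator
$\mathcal T_y=\int_K\pi(kyk^{-1})dk$ has finite rank and trace $\Theta_\pi(y)$.

\emph{(a) The image of $\mathcal T_y$ lies in $V^{K(n)}$ for some $n$ with
$q^n\ll\|y\|_{\reg}^C$.} We make the argument of \cite{HC80} quantitative. All the
spaces $\pi(m)V_1$, $m\in M^+$, are fixed by one compact open subgroup
$P_0\subset P$. As $\mathcal T_y$ commutes with $K$, it suffices to show that the
image of Haar measure on $K\times P_0$ under $(k,p)\mapsto kyk^{-1}p$ is left
$K(n)$-invariant. With $y'=kyk^{-1}$, this map is given near $(k,p)$ by
\[
 (X,Y)\longmapsto\exp(\Psi(X,Y))\,y'p,\qquad
 \Psi(X,Y)=\log(e^Xy'e^{-X}e^Yy'^{-1}),\qquad X\in\fg,\ Y\in\fp .
\]
The differential $d\Psi(X,Y)=(1-\Ad y')X+\Ad(y')Y$ is surjective, because a vector
orthogonal to its image is both semisimple and nilpotent. This holds over
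$\bar F$ whenever $D(y')\ne0$. By the Nullstellensatz applied to the maximal
minors, $d\Psi$ has a right inverse of norm $\ll\|y\|_{\reg}^C$. On a ball of
radius $r\le c\|y\|^{-C}$, the map $\Psi-d\Psi$ has Lipschitz constant
$\ll r\|y\|^{C}$. Hence, on a ball of radius $c\|y\|_{\reg}^{-C'}$, the map $\Psi$
is $d\Psi$ composed with an isometric bijection of the ball. It therefore carries
Haar measure to Haar measure on a lattice, and this lattice contains
$\varpi^n\mathfrak k$ with $n$ as claimed. Partitioning $K\times P_0$ into such
balls proves (a).

\emph{(b) The space $V^{K(n)}$ lies in the sum of the $\pi(km)V_1$ with
$1\le|\alpha(m)|\ll q^n$ for all $\alpha\in S$.} Let $\bar N_\alpha\subseteq\bar N$
be the unipotent radical of the maximal parabolic subgroup attached to $\alpha$.
Choose $a\in A$ central in its Levi factor, with $|\alpha(a)|>1$. By Jacquet's
lemma, for $v\in V_1$ there is $v'\in V_1$ such that $v-\pi(a^{-1})v'$ vanishes in
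the Jacquet module for $\bar N_\alpha$. These differences lie in a
finite-dimensional space, so they are killed by averaging over one compact
subgroup of $\bar N_\alpha$. If $m\in M^+$ and $q^{-n}|\alpha(m)|$ is large, then
$m$ conjugates this subgroup into $K(n)$. So $\pi(m)v$ and $\pi(ma^{-1})v'$ have
the same average over $K(n)$. Iterating proves (b).

\emph{(c)} Choose an integer $r$ such that the Moy--Prasad group $G_{x_0,r+}$
lies in $K(n_1)$. For a facet $\sigma$ let $e_\sigma$ be the projector onto the
$G_{\sigma,r+}$-fixed vectors. We use the following theorem of
Meyer--Solleveld \cite{MS10}, in the form given in \cite[1.7]{BKV16}: if $\Sigma$
is a finite convex subcomplex of the building, then
$\sum_{\sigma\in\Sigma}(-1)^{\dim\sigma}e_\sigma$ is the identity on
$V^{G_{x,r+}}$ for every $x\in\Sigma$. Let $\Sigma$ be the fixed-point set of
$K(n')$, where $n'=Cn+O(1)$ is large enough that $\Sigma$ contains the points
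$kmx_0$ from (b). Its radius is $\le Cn+O(1)$. By (a) and (b),
\[
 \Theta_\pi(y)=\sum_{\sigma\in\Sigma}(-1)^{\dim\sigma}\tr(e_\sigma\mathcal T_y).
\]
Write $\sigma=x\sigma_0$, with $\sigma_0$ a face of a fixed chamber and
$\|x\|\ll q^{Cn}$. Each coset $xK$ occurs a bounded number of times. The function
$\tr(e_{\sigma_0}\pi(\cdot))$ is a finite sum of matrix coefficients, so the term
of $\sigma$ is $\ll\int_K\Xi_d(x^{-1}kyk^{-1}x)dk$. Summing gives the lemma.
\end{proof}

\begin{prop}\label{domT}
The functions $\Phi(g,u)=\Theta_\pi(gu)\one_{\mathcal E}(u)$, with
$(\mathcal E,R)=(U_{n+1}\setminus U_n,R_n)$ or $(U_{n_0},1)$, form a dominated
family.
\end{prop}

\begin{proof}
By \eqref{HC}, the part where $|D(gu)|<H^{-b}$ has integral
$\ll H^{C-b(s_0-1/2)}$ over $G_T\times U$, which is acceptable for large $b$. On
the rest apply Lemma \ref{majorant}, with $x=nmk$ and
$dx=\delta(m)^{-1}dn\,dm\,dk$. Since $\|u\|\ge R^2$, we have
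$\max(\|n\|,\|un\|)\ge R$ for every $n$. Now use Lemma \ref{criterion}.
\end{proof}

\subsection{Reduction Step 4: Non-tempered Whittaker functions}
For split groups, Bessel functions are locally orbital integrals
\cite{Ba05,LM13}. The next lemma gives this for every $G$. For $\alpha\in S$ let
$\Delta_\alpha$ be defined like $\Delta$, with $P$ replaced by the standard
maximal parabolic subgroup attached to $\alpha$. It is left $\bar N$-invariant
and right $N$-invariant, and it restricts to a character of the Levi factor.

\begin{lem}\label{support}
Suppose $U=N$ and fix a sufficiently large $n$. Let $W$ be a function on $G$ with
$W(ugk)=\psi(u)W(g)\chi_n(k)$ for $u\in N$ and $k\in K_n$. For every compact
$\Omega\subset G$, the set $\operatorname{supp}W\cap N\Omega N$ is relatively
compact modulo $N$.
\end{lem}

\begin{proof}
Write $f=\sum_{\alpha\in S}f_\alpha$ with $f_\alpha\in\fg_{-\alpha}$. Each
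$f_\alpha$ is non-zero, since $[\fg_0,f]=\fg_{-2}$. Let $S'$ be a connected
component of $S$. We claim that if $k\in K$ and $\Ad(k)f\in\fg_{\ge-2}$, then
\begin{equation}\label{alt}
 \max_{\alpha\in S'}\Delta_\alpha(wk)>0\qquad\text{or}\qquad
 \min_{\alpha\in S'}|(\Ad(k)f)_{-\alpha}|>0 .
\end{equation}
This follows from the familiar description of the cells of the Peterson variety.
Let $k\in P\sigma N$ with $\sigma$ in the Weyl group. Since
$\Ad(N)f\subseteq f+\fp$, each $\sigma\alpha$, $\alpha\in S$, is negative or
simple. Let $I$ be the set of $\alpha$ for which it is simple, and $w_I$ the
corresponding longest element. Then $w_0\sigma w_I$ keeps all simple roots
positive, so $w_0\sigma=w_I$. If $\alpha\in S'\setminus I$, then
$\Delta_\alpha(wk)\ne0$. If $S'\subseteq I$, then $\sigma$ fixes the roots of
$S'$, and the second alternative holds.

Now let $W(y)\ne0$ and write $ya_n=umk$. For $Z\in\fn$ with $|Z|\le cq^{-n}$ we
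have
\[
 y\cdot a_n\exp(\Ad(k^{-1})Z)a_n^{-1}=u\exp(\Ad(m)Z)u^{-1}\cdot y .
\]
Comparing the two characters gives
\begin{equation}\label{hess}
 \Ad(k)f-\varpi^{2n}\Ad(m^{-1})f\in\fp+O(q^{-n}).
\end{equation}
So $\Ad(k)f$ is within $O(q^{-n})$ of $\fg_{\ge-2}$. By compactness, if $n$ is
large then one of the two quantities in \eqref{alt} is at least a positive
constant independent of $y$ and $n$. Fix such an $n$, large enough. The
$\fg_{-\alpha}$-component of \eqref{hess} shows that $|\alpha(m)|\ll1$ for all
$\alpha\in S$. In the second alternative it also shows that $|\alpha(m)|\gg1$ for
$\alpha\in S'$.

In the first alternative we use $y\in N\Omega N$. It implies that
$\Delta_\alpha(wya_n)=\Delta_\alpha(wmw^{-1})\Delta_\alpha(wk)$ is bounded. Hence,
for some $\alpha\in S'$,
$\Delta_\alpha(wmw^{-1})=\prod_{\gamma\in S'}|\gamma(m)|^{-c_\gamma}$ is bounded,
where all $c_\gamma>0$. Again $|\gamma(m)|\gg1$ for $\gamma\in S'$. Finally, the
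rational characters of $G$ are bounded above and below on $N\Omega N$. So $m$
lies in a compact set.
\end{proof}

\section{Double Cosets and Stevens' Torus Action}

For $\alpha\in S$ let $\ell_\alpha:N\to\fg_\alpha$ be the homomorphism given by
the $\fg_\alpha$-component of the logarithm. Put $\ell=(\ell_\alpha)_{\alpha\in S}$.
Fix an integer $k_0\ge1$ and, for each $I\subseteq S$, a cocharacter $\mu_I$ of
$A$ which pairs to $k_0$ with the roots in $I$ and to $0$ with the other simple
roots.

\subsection{A measure on $N$}
The measure $dx/\Delta(xw)$ on $N$ is invariant under conjugation by $M$. Let
$\kappa$ be its restriction to the set where $\|x\|\le H^{B'}$ and
$\Delta(xw)\ge H^{-B'}$. Here $B'$ is any constant depending on $B$.

\begin{lem}\label{oneside}
We have $\kappa(N)\la1$. For $r,\varrho\ge1$,
\[
 \kappa\{x:\|x\|\ge r,\ |\ell(x)|\le\varrho\}\la\varrho\,r^{-c}.
\]
\end{lem}

\begin{proof}
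Put $a=\mu_S(\varpi)$. Choose a compact open subgroup $N_0\subset N$ with
$aN_0a^{-1}\subseteq N_0$, and let $\mathcal S=N_0\setminus aN_0a^{-1}$. By Lemma
\ref{Delta} and left $\bar P$-equivariance, $\Delta(xw)^{-s}$ is integrable on
$N_0$ for $s<1$. Conjugation by $a^j$, for some $j\ll\log H$, moves the support
of $\kappa$ into $N_0$. After any conjugation of this size we have
$\Delta(xw)^{-1}\le H^{O(1-s)}\Delta(xw)^{-s}$ on the support. Taking $s$ near $1$
gives the first claim.

For the second we may assume $r$ large. The set in question is covered by the
shells $a^{-j}\mathcal Sa^j$ with $q^j\gg r^c$ and $j\ll\log H$, and conjugation
by $a^j$ multiplies $\ell$ by $\varpi^{k_0j}$. So it suffices to prove
\begin{equation}\label{thin}
 \int_{x\in\mathcal S,\ |\ell(x)|\le\tau}\Delta(xw)^{-s}dx\ll_s\tau\qquad(\tau>0).
\end{equation}
View $\mathcal S$ as a compact open subset of $\bar P\backslash G$. A small compact
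open subgroup $\bar N_1\subset\bar N$ acts on it from the right, say by
$x\mapsto x\cdot b$. If $\bar N_1$ is small enough, the action preserves $dx$. It
also preserves $\Delta(xw)$, because $w^{-1}\bar Nw=N$. By averaging over
$\bar N_1$, \eqref{thin} follows from
\[
 \vol\{b\in\bar N_1:|\ell(x\cdot b)|\le\tau\}\ll\tau
 \qquad\text{uniformly for }x\in\mathcal S .
\]
By compactness and the implicit function theorem, we need only show that
$b\mapsto\ell(x\cdot b)$ has non-zero differential at $b=1$ whenever $x\ne1$ and
$\ell(x)=0$.

This differential sends $Y\in\bar\fn$ to the height one part of $\Ad(x)Y$. If it
vanishes, then $\Ad(x^{-1})\fg_{-\alpha}\subseteq\bar\fn^\perp=\bar\fp$ for all
$\alpha\in S$. Let $X$ be the non-zero component of $\log x$ of least height
$i$; here $i\ge2$. Taking the part of height $i-1$ gives $[X,\fg_{-\alpha}]=0$ for
all $\alpha\in S$. These spaces generate $\bar\fn$, whose centralizer lies in
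$\bar\fp$. This contradicts $0\ne X\in\fn$.
\end{proof}

\subsection{A measure on a double coset}
For $t\in M$ define a measure on $N\times N$ by
\[
 d\nu_t=\delta(t)^{1/2}\,\omega(x_1wtx_2)\,dx_1dx_2 .
\]

\begin{lem}\label{marginal}
Uniformly in $t$, both marginals of $\nu_t$ are $\la\kappa$, for a suitable $B'$.
In particular $\nu_t(N\times N)\la1$. Also, for $r\ge1$,
\[
 \nu_t\{\|x_1\|,\|x_2\|\le r\}\la r^C\delta(t).
\]
\end{lem}

\begin{proof}
For $y=x_1wtx_2$ we have
\[
 \Delta(wy)=\delta(t)^{1/2},\qquad\Delta(y)=\delta(t)^{1/2}\Delta(x_1w),\qquad
 \Delta(wyw)=\delta(t)^{1/2}\Delta(x_2w).
\]
Let $y$ satisfy \eqref{good}. Write $x_1wt\in\bar Pv$ and $wtx_2w\in v'wP$ with
$v,v'\in N$. Thus $v$ is independent of $x_2$, and $v'$ is independent of $x_1$.
Then $\Delta(yw)=\Delta(y)\Delta(vx_2w)=\Delta(x_1v'w)\Delta(wyw)$, so the density
of $\nu_t$ is
\[
 \frac1{\Delta(x_1w)\Delta(vx_2w)}=\frac1{\Delta(x_1v'w)\Delta(x_2w)} .
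\]
By \eqref{coord} and \eqref{good}, the elements $x_1,x_2,vx_2,x_1v'$ lie in the
set defining $\kappa$ if $B'$ is large. Integrate the first expression in $x_2$,
or the second in $x_1$, and use $\kappa(N)\la1$. This bounds the marginals.

For the last claim write $x_1wt=\bar nmk$. Then
$\delta(t)^{-1/2}=\Delta(x_1wtw^{-1})\ll\delta(m)^{1/2}$, and
$\Delta(yw)=\delta(m)^{1/2}\Delta(kx_2w)$. So the density is
$\ll\delta(t)/\Delta(kx_2w)$, and $\Delta(kx_2w)\ge H^{-O(1)}$ on its support. The
function $g\mapsto\Delta(kgw)$ is right invariant under $\bar P\cap K$. Therefore
$\int_{\|x_2\|\le r}\Delta(kx_2w)^{-s}dx_2\ll\int_{G_r}\Delta^{-s}\ll_sr^C$. Take
$s$ near $1$ and integrate trivially in $x_1$.
\end{proof}

\subsection{The torus action}
Let $I\subseteq S$ be stable under $-w_0$. For $\zeta\in\fo^\times$ put
$a=\mu_I(\zeta)$ and $a'=waw^{-1}$. As in \cite{St87}, define
\[
 \zeta*_I(x_1,x_2)=(a'x_1a'^{-1},\,ax_2a^{-1}).
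\]
This sends $y=x_1wtx_2$ to $a'ya^{-1}$, so it preserves $\omega(y)$ and $\nu_t$.

\begin{lem}\label{stevens}
Let $\alpha\in I$ and fix a lattice $\fL_\alpha\subset\fg_\alpha$. For every finite
measure $\nu$ on $N\times N$ invariant under $*_I$, every $Y\in\fg_\alpha$ and
every $\varrho\ge1$,
\[
 \nu\Bigl\{\max_i|\ell_\alpha(x_i)|>\varrho,\ \
 \ell_\alpha(x_1)+\ell_\alpha(x_2)\in Y+\fL_\alpha\Bigr\}
 \ll\varrho^{-1/(2k_0)}\,\nu(N\times N).
\]
\end{lem}

\begin{proof}
Along an orbit the sum is
$\zeta^{-k_0}\ell_\alpha(x_1)+\zeta^{k_0}\ell_\alpha(x_2)$. In a suitable
coordinate, the condition forces $|\mathcal P(\zeta)|\ll1$ for a polynomial
$\mathcal P$ of degree at most $2k_0$ having a coefficient larger than $\varrho$.
By Lagrange interpolation, such $\zeta$ have measure $\ll\varrho^{-1/(2k_0)}$.
\end{proof}

\section{Estimating Generalized Kloosterman Integrals}

For $g\in G_T$ let $\sigma_g$ be the measure $\omega(n^{-1}gun)\,dn\,du$ on
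$N\times U$, and let $|\sigma_g|$ be its mass. It is zero unless
$\Delta(wg)\ge H^{-B}$, which we assume. Write $g=v_1wtv_2$ with $v_i\in N$, so
that $\Delta(wg)=\delta(t)^{1/2}$. We use the coordinates
\[
 n_1=n^{-1},\quad n_2=un,\qquad x_1=n_1v_1,\quad x_2=v_2n_2,\qquad
 n^{-1}gun=x_1wtx_2 .
\]

\begin{prop}\label{spread}
We have $\int_{G_T}|\sigma_g|\,\Xi(g)\,dg\la1$. For a fixed lattice
$\fL\subset\fg_2$,
\[
 \int_{G_T}\ \sup_{Y\in\fg_2}\ \sigma_g\Bigl\{\max_i\|n_i\|\ge R,\
 \pr(u)\in Y+\fL\Bigr\}\,dg\la T^CR^{-c}.
\]
\end{prop}

\begin{proof}
Let $\mathcal C$ be a condition on $x_1,x_2,\|n_1\|,\|n_2\|$. Replace $g$ by $gv$
and average over $v\in N\cap K$. This replaces $u$ by $vu$, which runs over the
open subgroup $(N\cap K)U$ of $N$, and it does not change $\|n_2\|$. So, up to a
constant factor,
\begin{equation}\label{thick}
 \int_{G_T}\sigma_g(\mathcal C)\,dg=
 \int_{G_T}\nu_t\{\mathcal C\text{ holds},\ n_2n_1\in(N\cap K)U\}\,
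 \frac{dg}{\Delta(wg)} .
\end{equation}
The same identity holds with a factor $\Xi(g)$ on both sides. By Lemma
\ref{Delta} and \eqref{Xi},
\[
 \int_{G_T,\ \Delta(wg)\ge H^{-B}}\frac{\Xi(g)\,dg}{\Delta(wg)}
 \ll_sH^{B(1-s)}\int_{G_T}\Xi^{1+s}\ll H^{(B+C)(1-s)}(\log T)^C .
\]
So this integral is $\la1$, and Lemma \ref{marginal} gives the first claim. As
$\Xi\gg T^{-C}$ on $G_T$, the same integrals without $\Xi$ are $\la T^C$.

For the second claim put $r=R^{c_1}$ and $\varrho=R^{c_2}$. Here $c_1<1/2$ is
small in terms of $G$, and $c_2$ is small in terms of $G$ and $c_1$. We cover the
set $\max_i\|n_i\|\ge R$ by four cases. In the first three we discard the
condition on $\pr(u)$, and by \eqref{thick} it is enough to bound the
$\nu_t$-measure by $T^CR^{-c}$.

\emph{Case 1: $\|x_1\|,\|x_2\|\le r$.} Then $\max_i\|v_i\|\ge R^{1/2}$, so
$\delta(t)\ll T^CR^{-c}$ by \eqref{coord}. By Lemma \ref{marginal} the measure is
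$\la r^CT^CR^{-c}$, which suffices for small $c_1$.

\emph{Case 2: $\|x_i\|>r$ and $|\ell(x_i)|\le\varrho$ for some $i$.} By Lemmas
\ref{marginal} and \ref{oneside} the measure is $\la\varrho r^{-c}$, which
suffices for small $c_2$.

\emph{Case 3: $\max_i|\ell_\alpha(x_i)|>\varrho$ for some $\alpha\notin S_2$.}
Here $\ell_\alpha(U)=0$. So the condition $n_2n_1\in(N\cap K)U$ confines
$\ell_\alpha(x_1)+\ell_\alpha(x_2)$ to the translate of a fixed lattice by
$\ell_\alpha(v_1v_2)$. Lemma \ref{stevens}, with $I=S$ and $\nu=\nu_t$, shows that
the measure is $\la\varrho^{-1/(2k_0)}$.

\emph{Case 4: $\max_i|\ell_\alpha(x_i)|>\varrho$ for some $\alpha\in S_2$.} Now we
keep $g$ fixed. In the coordinates $(x_1,x_2)$, the measure $dn\,du$ lives on the
set $x_2x_1\in v_2v_1U$. It is an integral, over $N/U$, of Haar measures on
cosets of $U\times U$. The set $S_2$ is stable under $-w_0$, and a positive root
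which does not occur in $U$ involves no root of $S_2$. Hence $*_{S_2}$ acts
trivially on $N/U\times N/U$. It preserves each of these cosets with its Haar
measure, and so it preserves $\sigma_g$. The map $\ell_\alpha$ on $U$ factors
through $\pr$, and
\[
 \ell_\alpha(u)=\ell_\alpha(x_1)+\ell_\alpha(x_2)-\ell_\alpha(v_1v_2).
\]
By Lemma \ref{stevens}, this case contributes $\ll\varrho^{-1/(2k_0)}|\sigma_g|$,
uniformly in $Y$. Integrating over $g$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The first bound follows from \eqref{dom} and the first part of Proposition
\ref{spread}. For the second, let $\rho_g$ be the image under $\pr$ of the complex
measure $\Phi(g,u)du$. For $Z\in\fg_{-2}$ put
$\hat\rho_g(Z)=\int\psi_F(-\langle Z,Y\rangle)\,d\rho_g(Y)$. Invariance under $L_0$
gives
\[
 I_\Phi(zgz^{-1})=\hat\rho_g(\Ad(z^{-1})f)\qquad(z\in L_0).
\]
Since $[\fg_0,f]=\fg_{-2}$, the map $z\mapsto\Ad(z^{-1})f$ is a submersion. So the
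image of Haar measure on $L_0$ has bounded density, and it is supported in the
dual of some lattice $\fL\subset\fg_2$. Plancherel's formula gives
\[
 \int_{L_0}|I_\Phi(zgz^{-1})|^2dz\ll\sum_{Y\in\fg_2/\fL}|\rho_g(Y+\fL)|^2
 \le|\rho_g|(\fg_2)\,\sup_Y|\rho_g|(Y+\fL).
\]
The set $G_T$ is stable under conjugation by $L_0$. Applying the Cauchy--Schwarz
inequality in $z$ and then in $g$, we obtain
\[
 \Bigl(\int_{G_T}|I_\Phi|\Bigr)^2\ll
 \int_{G_T}|\rho_g|(\fg_2)\,dg\cdot\int_{G_T}\sup_Y|\rho_g|(Y+\fL)\,dg .
\]
By \eqref{dom} and Proposition \ref{spread}, this is
$\la T^C(T^CR^{-c}+H^{-1})$. There are finitely many nilpotent orbits, so one
$\theta$ serves for all of them.
\end{proof}

\section{Proof of Local Integrability}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the families of Propositions \ref{domK} and \ref{domT}, and let $I_n$
denote a function $I_\Phi$ belonging to the parameter $R_n$. By Theorem \ref{key},
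\begin{equation}\label{pieces}
 \int_{G_T}|I_n|\ll T^CR_n^{-\theta/2},\qquad
 \int_{G_T}|I_n|\,\Xi\ll_\epsilon(TR_n)^\epsilon .
\end{equation}
By \eqref{HC}, or trivially for Kloosterman integrals, the norm of $I_n$ in
$L^{2s_0}(G_T)$ is $\ll(TR_n)^C$. The same bounds hold for the initial piece, with
$R=1$. Since $2s_0>1$, H\"older's inequality gives $\epsilon_G>0$, depending only
on $G$, such that the norm of $I_n$ in $L^{1+\epsilon_G}(G_T)$ is
$\ll_TR_n^{-c}$. Hence $\sum_nI_n$ converges absolutely in
$L^{1+\epsilon_G}_{\loc}$, and also almost everywhere. To obtain \eqref{global},
use the second bound in \eqref{pieces} for the $O(\log T)$ indices with
$R_n^{\theta/2}\le T^C$, and the first bound for the others. In view of
\eqref{limJ} and \eqref{limB}, this proves (1).

The bounds are uniform in the sets $\mathcal E$ of Proposition \ref{domK}. Cutting
$U_a\times U_b$ along the sets $U_{n+1}^2\setminus U_n^2$, we conclude that
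\begin{equation}\label{rect}
 \int_{U_a\times U_b}\varphi(u_1gu_2)\psi^{-1}(u_1u_2)\,du_1du_2
 \quad\text{converges in }L^{1+\epsilon_G}_{\loc}\text{ as }a,b\to\infty
\end{equation}
independently, for every $\varphi$ as in that proposition.

Now let $U=N$ and let $\pi$ be arbitrary. The space $\pi_{N,\psi}$ is
finite-dimensional \cite{BH03}. So it suffices to treat
$B_{\lambda,\tilde\lambda}$ with $\tilde\lambda=(v,\cdot)_\psi$. Replacing $v$ by
$e_nv$ for a large $n$ changes neither $\tilde\lambda$ nor the later terms of
\eqref{limW}. Lemma \ref{support} then applies to $W(g)=\lambda(\pi(g)v)$. Given a
compact $\Omega$, it shows that $W$ agrees on $N\Omega N$ with a smooth
$\psi$-equivariant function which is compactly supported modulo $N$. Such a
function is $\int_N\varphi(ug)\psi^{-1}(u)du$ for some $\varphi\in C_c^\infty(G)$.
So on $\Omega$ the $b$-th term of \eqref{limW} equals the integral \eqref{rect},
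for all $a$ large in terms of $b$. Hence \eqref{limW} converges in
$L^{1+\epsilon_G}(\Omega)$. This proves (2).
\end{proof}

\begin{rmk}
For $\GL_n$ and $U=N$, the sequence \eqref{limW} converges pointwise on the open
Bruhat cell to $\lambda(v)j_\pi(g)$, where $j_\pi$ is Baruch's Bessel function
\cite{Ba05}. So the proof shows that $j_\pi\in L^{1+\epsilon_G}_{\loc}$, which
includes the main theorem of \cite{Mi22}.
\end{rmk}

\section{Applications of Theorem \ref{main}}

Put $U^+=\exp\fg_{\ge1}$. Suppose that the orbit is maximal in the wave front set
of $\pi$. By \cite{MW87}, and \cite{Va14} for $p=2$, the space $\pi_{U,\psi}$ is
then a non-zero finite multiple of the Heisenberg representation of $U^+$. In
particular it is finite-dimensional if $\fg_1=0$.

\begin{cor}
Let $\pi$ be irreducible and tempered, and let the orbit be maximal in its wave
front set. Then $B_{\lambda,\tilde\lambda}$ is locally integrable for all
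$\lambda,\tilde\lambda$ which are smooth under $U^+$. This condition is automatic
if $\fg_1=0$.
\end{cor}

\begin{proof}
Each element of $U^+$ fixes $\psi$ and normalizes $U_n$ for large $n$. So the
pairing of Proposition \ref{pairing} is $U^+$-invariant. It is non-degenerate, and
$\pi_{U,\psi}$ is admissible under $U^+$. Hence each twisted Jacquet module is the
smooth dual of the other, and all smooth functionals are of integral type.
\end{proof}

In spite of Theorem \ref{counter}, all hypotheses on $\pi$ can be removed if the
model is adapted to its Langlands data. Let $\pi$ be any irreducible smooth
representation. It is the image of the convergent intertwining integral
$\mathcal A\phi(g)=\int_{\bar N_Q}\phi(\bar vg)\,d\bar v$ on
$\operatorname{Ind}_Q^G(\tau\otimes\chi)$. Here $Q=L_QN_Q$ is a standard parabolic
subgroup, $\tau$ is irreducible and tempered, and $\chi$ is a positive character
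of $L_Q$, strictly dominant for $Q$. Take $(U,\psi)$ in $L_Q$ with
$\tau_{U,\psi}\ne0$, for instance from a maximal orbit. Let $j$ be the function
of a non-zero $B_{\lambda,\tilde\lambda}$ of integral type for $\tau$.

\begin{thm}\label{all}
The function defined almost everywhere on $G$ by
\[
 j^G(\bar vmv)=\delta_Q(m)^{-1/2}\chi(m)\,j(m)
 \qquad(\bar v\in\bar N_Q,\ m\in L_Q,\ v\in N_Q)
\]
is non-zero and locally integrable. It is the generalized matrix coefficient of a
$(\bar N_QU,\psi)$-equivariant functional on $\pi$ and an
$(N_QU,\psi^{-1})$-equivariant functional on $\tilde\pi$.
\end{thm}

\begin{proof}
Fix $T$. In $\int_{G_T}|j^G|$ we may replace $|j|$ by its average over double
cosets of $K\cap L_Q$. By \eqref{global} and \eqref{Xi} for $L_Q$, this average is
$\ll\|m\|^\epsilon\,\Xi_{L_Q}(m)$. By Lemma \ref{Delta} it is therefore
$\ll\|m\|^{2\epsilon}\Delta_{L_Q}(m)^{-s}$ for $0<s<1$. Up to a character of $G$,
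both $\chi$ and $\delta_Q$ are products of positive powers of the $\Delta_\alpha$,
for the simple roots $\alpha$ outside $L_Q$. For $g=\bar vmv\in G_T$ the values
$\Delta_\alpha(m)=\Delta_\alpha(g)$ are bounded. So $\delta_Q(m)\ll1$, and
$\chi(m)\ll\delta_Q(m)^{b}$ for some $b>0$. Also $\|m\|\ll\delta_Q(m)^{-C}$, as in
\eqref{coord}. Since $\Delta(g)=\delta_Q(m)^{1/2}\Delta_{L_Q}(m)$, the averaged
integrand is $\ll\Delta(g)^{-s}$ for small $\epsilon$ and $s$ near $1$. It is
integrable by Lemma \ref{Delta}.

For $\eta\in C_c^\infty(G)$ define an element of the induced representation by
\[
 \phi_\eta(x)=\int_{L_Q}\int_{N_Q}\eta(x^{-1}mv)\,\delta_Q(m)^{1/2}\chi(m)\,
 \tau(m)\tilde\lambda\,dv\,dm .
\]
Truncate the integral $\mathcal A\phi_\eta(1)$ to compact open sets stable under
conjugation by $K\cap L_Q$. The truncations lie in a fixed finite-dimensional
subspace of $\tau$, so $\lambda$ commutes with the limit. As
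$dg=\delta_Q(m)\,d\bar v\,dm\,dv$, we get
$\lambda(\mathcal A\phi_\eta(1))=\int\eta\,j^G$. The map
$\eta\mapsto\mathcal A\phi_\eta\in\pi$ intertwines left translation with $\pi$, so
it is $\eta\mapsto\pi(\eta)\tilde\lambda'$ for a linear form $\tilde\lambda'$ on
$\tilde\pi$. Thus $j^G$ is a non-zero generalized matrix coefficient of $\pi$.
Since $\pi$ is irreducible, its two functionals inherit the equivariance of $j^G$.
\end{proof}

For $G=\GL_n(F)$ the representation $\tau$ is generic, and we can take
$U=N\cap L_Q$. So every irreducible smooth representation of $\GL_n(F)$ has a
locally integrable Bessel function for a pair of possibly degenerate characters
of maximal unipotent subgroups.

\appendix
\section{A Unitary Counterexample on $\SO(7)$}

We prove Theorem \ref{counter}. Failures of local integrability are known in other
settings, for spherical characters \cite{RR96} and for the inversion kernel of
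minimal representations of real orthogonal groups \cite{KM11}.

On $V_0=F^d$, with coordinates $x=(x_0,x')$, put
\[
 \mathsf Q(x)=x_0^2+\mathsf Q'(x'),\qquad
 \mathsf Q'(x')=x_1x_2+\dots+x_{d-2}x_{d-1},
\]
and $(x,y)=\mathsf Q(x+y)-\mathsf Q(x)-\mathsf Q(y)$. Let $G$ be the special
orthogonal group of the form $\mathsf Q(x)-z_+z_-$, acting from the right on
vectors $(z_+,x,z_-)$. Let $\Pi$ be the space of locally constant functions on the
non-zero isotropic vectors with $\phi(\gamma z)=|\gamma|^{-d/2}\phi(z)$ for
$\gamma\in F^\times$. Write $\phi(x)$ for $\phi(1,x,\mathsf Q(x))$. This is a
unitary degenerate principal series, self-dual under $\int_{V_0}\phi\phi'$.

The group $U\cong V_0$ acts by translations. With $\psi(x)=\psi_F(x_0)$, it is the
datum of an orbit of type $(3,1^{d-1})$. An element
$m=(\gamma,k)\in L=F^\times\times\SO(V_0)$ acts by
$|\gamma|^{-d/2}\phi(\gamma^{-1}xk)$. The element
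$\iota:(z_+,x,z_-)\mapsto(z_-,-x,z_+)$ acts by
$|\mathsf Q(x)|^{-d/2}\phi(-x/\mathsf Q(x))$.

An isotropic vector $(0,x,z_-)$ is fixed by $x^\perp\subseteq U$. The character
$\psi$ is non-trivial on $x^\perp$, because $\mathsf Q(x)=0$. Hence
$\Pi_{U,\psi}=C_c^\infty(V_0)_{U,\psi}$ has dimension one. Exactly one irreducible
summand $\pi$ of $\Pi$ has $\pi_{U,\psi}\ne0$, and
$J_\pi=J_\Pi=B_{\lambda,\tilde\lambda}$, where
\[
 \lambda(\phi)=\lim_n\int_{U_n}\phi(x)\psi_F(-x_0)\,dx,\qquad
 \tilde\lambda(\phi)=\lim_n\int_{U_n}\phi(x)\psi_F(x_0)\,dx .
\]
These limits stabilize by Proposition \ref{pairing}, applied with one vector in
$C_c^\infty(V_0)$.

An element $m\in L$ carries the function $\psi_F(x_0)$ to
$|\gamma|^{-d/2}\psi_F((b(m),x))$, where $b(m)=\gamma^{-1}(\frac12,0,\dots,0)k^{-1}$.
The map $b$ is a submersion. By Witt's theorem
$b(m_0)=(\frac12,1,0,\dots,0)$ for some $m_0$. Fix $j$ large, and let
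$\mathcal B=b(m_0)+\varpi^j\fo^d=\mathcal B_0\times\mathcal B'$. Choose
$\vartheta\in C_c^\infty(L)$, supported in $m_0L_0\cap b^{-1}(\mathcal B)$, such that
$b$ carries $|\gamma|^{-d/2}\vartheta(m)dm$ to $\one_{\mathcal B}\,db$. For
$\xi\in F$ put $\vartheta_\xi(m)=\vartheta(m)\psi_F(\xi\mathsf Q'(b(m)'))$. Since
$L_0$ preserves every $U_n$, we can integrate over $m$ before taking the limit in
$\tilde\lambda$. So $\Pi(\vartheta_\xi)\tilde\lambda$ is the vector
\[
 \phi_\xi(x)=\int_{\mathcal B}\psi_F\bigl(\xi\mathsf Q'(b')+(b,x)\bigr)\,db
 \ \in C_c^\infty(V_0).
\]
For large $|\xi|$, completing the square in each hyperbolic plane gives
\[
 \phi_\xi(x)=q^{-j}|\xi|^{-(d-1)/2}\,\psi_F\bigl(x_0-\mathsf Q'(x')/\xi\bigr)\,
 \one_{|2x_0|\le q^j}\,\one_{x'\in-\xi\mathcal B'} .
\]

Fix a compact open subgroup $U'\subset\ker\psi$. Let $\eta_\xi\in C_c^\infty(G)$ be
the density of the image of $\vartheta_\xi(m)\,du_1\,dm\,du_2$ under the open
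embedding $(u_1,m,u_2)\mapsto u_1\iota mu_2$, where $du_i$ is the probability
measure on $U'$. Then $J_\pi(\eta_\xi)=\lambda(\Pi(\iota)\phi_\xi)$. The
substitution $x\mapsto-x/\mathsf Q(x)$ has Jacobian $|\mathsf Q(x)|^{-d}$, so
\[
 J_\pi(\eta_\xi)=\lim_n\int_{x/\mathsf Q(x)\in U_n}
 |\mathsf Q(x)|^{-d/2}\,\psi_F\bigl(x_0/\mathsf Q(x)\bigr)\,\phi_\xi(x)\,dx .
\]
Put $t=\mathsf Q(x)$. For large $|\xi|$, the norm defined by the lattice
$\Lambda_2$ is constant on the support of $\phi_\xi$. So the truncation is a
condition $|t|\ge r_n$, with $r_n\to0$. The form $\mathsf Q'$ carries the measure
on $-\xi\mathcal B'$ to a fixed multiple of $|\xi|^{d-3}dt$ on
$\xi^2\varpi^j\fo$. Also $x_0^2$ lies in this ideal, and $\psi_F(x_0^2/\xi)=1$.
Up to a positive factor independent of $\xi$, the last integral is therefore
\[
 |\xi|^{(d-5)/2}\int_{r_n\le|t|\le|\xi|^2q^{-j}}|t|^{-d/2}\psi_F(-t/\xi)
 \int_{|2x_0|\le q^j}\psi_F\bigl(x_0(1+t^{-1})\bigr)\,dx_0\,dt .
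\]
The inner integral restricts $t$ to $t^{-1}\in-1+2\varpi^j\fo$, where
$\psi_F(-t/\xi)=1$. Hence there is $c_0>0$ such that
\[
 J_\pi(\eta_\xi)=c_0\,|\xi|^{(d-5)/2}\qquad\text{for all large }|\xi|.
\]

On the other hand, $\eta_\xi=\eta_0\cdot\psi_F(\xi\,\mathsf Q'(b(m)'))$, and the
phase $\mathsf Q'(b(m)')$ is a submersion on the support of $\eta_0$. If $J_\pi$
were locally integrable, the Riemann--Lebesgue lemma would give
$J_\pi(\eta_\xi)\to0$. This is false for $d\ge5$. If $J_\pi$ were a measure,
$J_\pi(\eta_\xi)$ would be bounded. This is false for $d\ge7$. \qed

\end{document}
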